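\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Haus}{\mathcal{H}^{n-2}}
\newcommand{\axis}{\mathcal{A}}
\newcommand{\blow}{\mathcal{B}}
\newcommand{\sing}{\mathcal{S}}
\newcommand{\free}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

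\title[Quantized collapse of rings in the Keller--Segel system]{Quantized collapse of rings\\ in the Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B44 (35K55, 35Q92, 92C17)}

\begin{document}

\begin{abstract}
We study finite time blow-up for the parabolic-elliptic Keller--Segel system in dimension $n\geq3$, under a rotational symmetry whose generic orbits have codimension two. The model case is axial symmetry in $\R^3$. We prove that every singularity away from the axis is an isolated ring, whose mass per unit length is an integer multiple of $8\pi$. No assumption is made on the profile or on the rate of the blow-up. We apply our estimates to show that thin rings of line density above $8\pi$ collapse onto rings, whatever their profile, and that this is stable under symmetric perturbations.
\end{abstract}
\maketitle

\section*{Introduction}

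\subsection*{Statement of the problem}
The Keller--Segel system describes diffusing particles that attract each other through the Newtonian potential of their own density. It models both chemotactic cells and self-gravitating Brownian particles. The \emph{density} $u\geq0$ and the \emph{potential} $v$ solve
\begin{equation}\label{KS}\tag{KS}
\begin{cases}
\partial_tu=\Delta u-\dv(u\nabla v) & \text{on } \R^n\times(0,T),\\
v=\Gamma*u & \text{on } \R^n\times(0,T),\\
u(\cdot,0)=u_0 & \text{on } \R^n,
\end{cases}
\end{equation}
where $\Gamma$ is the fundamental solution of $-\Delta$. The mass of $u$ is conserved, but $u$ may become unbounded in finite time; see Biler~\cite{Biler} for the general theory. We ask where the mass goes at the blow-up time, and how much of it a singularity can carry.

In the plane the answer is rigid. Senba~\&~Suzuki~\cite{SenbaSuzuki} proved that there are finitely many blow-up points, and that each interior one carries a Dirac mass of weight at least $8\pi$. Suzuki~\cite{Suzuki1,Suzuki2} developed the scaling analysis according to which this weight is an integer multiple of $8\pi$. For $n\geq3$, point singularities obey no such rule. They may carry no mass at all~\cite{GlogicSchorkhuber}, or an arbitrary positive mass~\cite{HMV,CGMN}.

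The planar mechanism can reappear in codimension two. Hou, Nguyen~\&~Song~\cite{HNS} constructed axisymmetric solutions in $\R^3$ that blow up on a circle. Buseghin, D\'avila, del~Pino \&~Musso~\cite{BDPM} obtained several circles, with a refined expansion of the rate. These solutions are built by perturbation of the planar steady state, so that their line density $8\pi$ is part of the construction. To our knowledge, it has remained open whether \emph{every} axisymmetric singularity away from the axis is a quantized ring, and whether ring collapse occurs for data that are far from this special profile.

The planar theory does not carry over, because a ring moves. In the plane, the mass in a region is a Lipschitz function of time, however concentrated the solution is. This confines the collapsing mass to a distance of order $\sqrt{T-t}$ from the blow-up point. A ring of thickness $\lambda$, on the other hand, is pulled towards the axis by its own attraction at a speed of order $\log\frac1\lambda$. The same logarithm governs the motion of vortex rings, and of vortices in lakes~\cite{DVS}. Without an upper bound on the blow-up rate, nothing seems to prevent a ring from leaving the parabolic region, or from reaching the axis before it collapses.

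\subsection*{Setting and results}
We write $\R^n=\R^k\times\R^l$ with $k\geq2$ and $l\geq1$, and we call \emph{symmetric} a function invariant under $SO(k)\times SO(l)$. Axial symmetry in $\R^3$ is the case $(k,l)=(2,1)$. For $X=(X',X'')$ we set
\[
\begin{aligned}
P(X)&=(|X'|,X''), & \Pi&=(0,\infty)\times\R, &&\text{if } l=1,\\
P(X)&=(|X'|,|X''|), & \Pi&=(0,\infty)^2, &&\text{if } l\geq2.
\end{aligned}
\]
For $x\in\Pi$, the orbit $\Sigma_x=P^{-1}(x)$ is called a \emph{ring}. Its measure is
\[ a(x)=\Haus(\Sigma_x)=c_{k,l}\,x_1^{k-1}x_2^{l-1}. \]
The \emph{axis} is the set $\axis=\R^n\setminus P^{-1}(\Pi)$. We identify symmetric functions with functions on $\Pi$. The symbol $\dd x$ is the Lebesgue measure of the plane, and $\dd\mu=a\dd x$, so that $\int_{\R^n}u\dd X=\int_\Pi u\dd\mu$.

An initial datum $u_0$ is \emph{admissible} if it is symmetric, non negative, not identically zero, and
\[ \|u_0\|:=\|u_0\|_{L^\infty}+\int_{\R^n}(1+|X|^2)\,|u_0|\dd X<+\infty. \]
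We denote by $T$ the maximal existence time of the corresponding solution. When $T<+\infty$, the \emph{blow-up set} $\blow$ consists of the points that have no neighborhood on which $u$ stays bounded as $t\to T$. Our main result is the following.

\begin{maintheorem}\label{thmA}
Let $u_0$ be admissible, and assume that $T<+\infty$. There exist a set $\sing\subset\Pi$, possibly empty and without accumulation point in $\Pi$, integers $N_x\geq1$ for $x\in\sing$, and a function $f\in L^1(\R^n)$, such that
\[ \blow\setminus\axis=\bigcup_{x\in\sing}\Sigma_x \]
and, in the sense of vague convergence of measures on $\R^n\setminus\axis$,
\[ u(t)\dd X\longrightarrow f\dd X+\sum_{x\in\sing}8\pi N_x\,\Haus|_{\Sigma_x}\qquad\text{as } t\to T. \]
Furthermore, each of these singularities is of type~II: for every $x\in\sing$ and every neighborhood $U$ of $x$, we have $\limsup_{t\to T}\,(T-t)\sup_Uu(t)=+\infty$.
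\end{maintheorem}

The second result says that such singularities do form, and that no other forms at the same time. It involves the free energy
\[ \free(u_0)=\int_{\R^n}u_0\log u_0\dd X-\frac12\int_{\R^n}u_0\,(\Gamma*u_0)\dd X. \]

\begin{maintheorem}\label{thmB}
Let $K_0\subset U\subset\Pi$, with $K_0$ compact and $U$ open, and let $L\geq1$. There exist $F_0,c>0$ with the following property. If $u_0$ is admissible and
\[ \int_{\R^n}(1+|X|^2)u_0\dd X\leq L,\qquad u_0\leq L\ \text{ on }\Pi\setminus K_0,\qquad \free(u_0)\leq-F_0, \]
then $T\leq e^{c\free(u_0)}$, the set $\blow$ does not meet the axis, and $\sing$ is a finite non empty subset of $U$. Furthermore,
\[ 8\pi\sum_{x\in\sing}N_x\leq\int_Uu_0\dd x+e^{c\free(u_0)}. \]
\end{maintheorem}

\begin{maincorollary}\label{corC}
Let $x_0\in\Pi$, let $U$ be a neighborhood of $x_0$, and let $m>8\pi$ and $L\geq1$. There exists $c>0$ such that the following holds for all sufficiently small $\eps>0$. Let $u_0=u^\sharp+u^\flat$ be admissible, where $u^\sharp$ is symmetric and vanishes outside the disc $B(x_0,\eps)\subset\Pi$, and
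\[ 0\leq u^\sharp\leq L\eps^{-2},\qquad \int_\Pi u^\sharp\dd x=m,\qquad \|u^\flat\|\leq L. \]
Then $T\leq\eps^c$, and $\blow$ is a union of rings $\Sigma_x$, $x\in U$, with $1\leq\sum_xN_x\leq m/(8\pi)$. In particular, if $m<16\pi$, then $\blow$ is exactly one ring, of density $8\pi$.
\end{maincorollary}

The threshold $8\pi$ is sharp: by Theorem~\ref{thmA}, a solution of total mass less than $8\pi a(x_0)$ cannot blow up near $\Sigma_{x_0}$. We shall also see that the data that blow up on exactly one ring contain a set which is open for $\|\cdot\|$ and dense for the $L^1$ norm, among admissible data. Our results do not describe singularities on the axis. They do not decide whether multiplicities $N_x\geq2$ occur, and they do not concern perturbations that break the symmetry.

\subsection*{Method of proof}
The symmetry reduces \eqref{KS} to a planar system with the weight $a$. Its Green function has an expansion of the kind proved for the lake equations by Dekeyser~\cite{Dekeyser}. We use the symmetric form of Dekeyser~\&~Van~Schaftingen~\cite{DVS}, and we prove it \emph{in the appendix}. In the \emph{first section} we show that singular rings are isolated.

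The \emph{second section} contains the main new estimate. The drift of a ring dissipates free energy. Since $\nabla a$ never vanishes, this bounds the logarithmic energy of the ring by the square root of the dissipation $D$. A Pohozaev identity, combined with Widman's hole-filling device~\cite{Widman}, bounds the local line density by $8\pi$ up to a power of the scale. The two facts together give
\[ F\geq-C\log(2+D) \]
for a localized free energy $F$. The general scheme of bounding the free energy by the dissipation in order to produce blow-up, for a dense set of data, is due to Winkler~\cite{Winkler}, who proved a power bound for radial solutions of the fully parabolic system. Here the logarithm is essential: it allows only a bounded average dissipation per dyadic interval of time.

\emph{In section~3} we deduce that, along a sequence of scales, the collapsing mass does stay in the parabolic region. We eliminate the diffuse part of the scaling limit by the strong maximum principle, an idea from Suzuki's planar analysis~\cite{Suzuki2}, and we obtain Theorem~\ref{thmA}. Theorem~\ref{thmB} and Corollary~\ref{corC} are proved \emph{in section~4}.

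\section{The reduced system}

\subsection{Basic framework}
We use the standard local theory~\cite{Biler}. An admissible datum generates a unique maximal mild solution $u\in C([0,T);L^1(\R^n))$, which is bounded on $\R^n\times[0,t]$ for every $t<T$. It is symmetric, it is smooth and positive for $t>0$, its mass $M$ is constant and its second moment is finite. If $T<+\infty$, then $\|u(t)\|_{L^\infty}\to+\infty$ as $t\to T$. On $\Pi$ the equation reads
\begin{equation}\label{divform}
a\,\partial_tu=\dv(aJ),\qquad J=\nabla u-u\nabla v,
\end{equation}
or, with the planar Laplacian,
\begin{equation}\label{nondivform}
\partial_tu=\Delta u+(\nabla\log a-\nabla v)\cdot\nabla u+u^2.
\end{equation}

We need three classical estimates~\cite{AronsonSerrin,Lieberman}. Let $b$ and $c$ be measurable and bounded by $A$ on $\mathcal C=B(0,1)\times(-1,0)$, and let $\mathcal C'=B(0,\frac12)\times(-\frac14,0)$. Consider the equation $\partial_sz=\Delta z+b\cdot\nabla z+cz$ on $\mathcal C$.
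\begin{enumerate}
\item[(P1)] A non negative weak subsolution satisfies $\sup_{\mathcal C'}z\leq C(A)\iint_{\mathcal C}z$.
\item[(P2)] A bounded solution is H\"older continuous on $\mathcal C'$, with an exponent and a constant that depend only on $A$ and $\sup|z|$.
\item[(P3)] A non negative solution satisfies $z(y',s')\leq C(A,\theta)\,z(y,s)$ for all points of $\mathcal C'$ such that $s-s'\geq\theta>0$.
\end{enumerate}

\subsection{The Green function}
For $x\neq y$ in $\Pi$, let $G(x,y)$ be the mean value of $\Gamma(X-Y)$ over $X\in\Sigma_x$ and $Y\in\Sigma_y$. This kernel is positive and symmetric, and
\[ v(x)=\int_\Pi G(x,y)u(y)\dd\mu(y). \]

\begin{proposition}\label{green}
Let $Q\subset\Pi$ be compact. For $x,y\in Q$ we have
\begin{equation}\label{expansion}
G(x,y)=\frac{1}{2\pi\sqrt{a(x)a(y)}}\log\frac1{|x-y|}+R(x,y),\qquad |R|+|\nabla_xR|\leq C.
\end{equation}
For $x\in Q$ and all $y\in\Pi$ we have
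\begin{equation}\label{kernelbounds}
G(x,y)\leq C\Big(1+\log_+\frac1{|x-y|}\Big),\qquad |\nabla_xG(x,y)|\leq\frac{C}{|x-y|}.
\end{equation}
\end{proposition}

The proof is given in Appendix~\ref{appendix}. Splitting the integral that defines $\nabla v$, we obtain the following consequence. If $B(x,\lambda)\subset Q$ and $u\leq A\lambda^{-2}$ on $B(x,\lambda)$, then
\begin{equation}\label{driftbound}
\lambda\,|\nabla\log a(x)-\nabla v(x)|\leq C(Q)\,(1+A+M).
\end{equation}

\subsection{Regularity where the mass is small}
The next lemma is a weighted version of the planar small mass criterion of~\cite{SenbaSuzuki}. We prove it by the usual point selection argument.

\begin{lemma}\label{epsreg}
Let $Q\subset\Pi$ be compact and let $M\leq L$. There exists $\eps_0=\eps_0(Q,L)>0$ with the following property. Assume that $B=B(x_0,r)\subset Q$, that $0\leq t_0<t_1<T$, and that
\[ \int_Bu(t)\dd x\leq\eps_0\qquad\text{for all } t\in[t_0,t_1]. \]
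Let $\kappa\geq0$ be such that $\kappa\,u(t_0)\leq1$ on $B$; the value $\kappa=0$ is allowed. Then, with $H_0=16e^8$, we have on $B\times(t_0,t_1]$:
\[ u\leq\frac{H_0}{\delta^2},\qquad \delta(x,t)=\min\big\{r-|x-x_0|,\ \sqrt{t-t_0+\kappa}\big\}. \]
\end{lemma}

\begin{proof}
The supremum $H$ of $\delta^2u$ is finite. Assume that $H>H_0$, and pick a point $(x_*,t_*)$ at which the values $\delta_*$ and $u_*$ satisfy $\delta_*^2u_*\geq H/2$. Set $\lambda=u_*^{-1/2}$, so that $\lambda^2\leq2\delta_*^2/H$ and $\lambda\leq\delta_*/4$. At the points of $B(x_*,2\lambda)\times(t_*-\lambda^2,t_*]$ with $t>t_0$, we have $\delta\geq\delta_*/2$, and thus $u\leq8\lambda^{-2}$. By \eqref{nondivform} and \eqref{driftbound}, the function
\[ \tilde u(y,s)=\lambda^2u(x_*+\lambda y,\,t_*+\lambda^2s) \]
satisfies $\partial_s\tilde u\leq\Delta\tilde u+b\cdot\nabla\tilde u+8\tilde u$ on the part of $\mathcal C$ where $t>t_0$, with $|b|\leq C(Q,L)$.

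If $t_*-\lambda^2<t_0$, then $\kappa\geq\delta_*^2-\lambda^2\geq\delta_*^2/4$, and therefore $\lambda^2u(t_0)\leq8/H$ on $B$. In every case, the function
\[ z=\big(e^{-8(s+1)}\tilde u-8/H\big)_+, \]
extended by $0$ for $t\leq t_0$, is a weak subsolution of $\partial_sz=\Delta z+b\cdot\nabla z$ on $\mathcal C$. By (P1),
\[ \tfrac12e^{-8}\leq z(0,0)\leq C\iint_{\mathcal C}z\leq C\eps_0. \]
This is false if $\eps_0$ is small enough.
\end{proof}

\subsection{The final measure}

\begin{proposition}\label{final}
Assume that $T<+\infty$, and let $\sing=\{x\in\Pi:\Sigma_x\subset\blow\}$. Then $\sing$ has no accumulation point in $\Pi$, and $u(t)\dd x$ converges vaguely on $\Pi$ to a measure
\[ \nu=f\dd x+\sum_{x\in\sing}m_x\delta_x,\qquad f\in L^1(\Pi,\mu),\quad m_x>0. \]
\end{proposition}

\begin{proof}
The virial identity
\[ \frac{\mathrm d}{\mathrm dt}\int_{\R^n}|X|^2u\dd X=2nM-(n-2)\int_{\R^n}uv\dd X \]
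shows that $\int_0^T\!\int uv\dd X\dd t$ is finite. Let $\varphi\in C_c^2(\R^n)$. Symmetrizing the nonlinear term and using $|X||\nabla\Gamma(X)|=(n-2)\Gamma(X)$, we find
\[ \Big|\frac{\mathrm d}{\mathrm dt}\int_{\R^n}\varphi u\dd X\Big|\leq C\|D^2\varphi\|_{L^\infty}\Big(M+\int_{\R^n}uv\dd X\Big). \]
Hence $u(t)\dd X$ has a vague limit on $\R^n$. In particular $u(t)\dd x$ has a vague limit $\nu$ on $\Pi$, and $\int a\dd\nu\leq M$.

Let $x$ be an interior point of a compact set $Q\subset\Pi$. If $\nu(\{x\})<\eps_0(Q,M)$, then Lemma~\ref{epsreg} applies on a small disc around $x$ for all times close to $T$, and $x\notin\sing$. Therefore the interior of $Q$ contains finitely many points of $\sing$, and each is an atom of $\nu$. Since $\blow$ is a union of orbits, $u$ is locally bounded on $\Pi\setminus\sing$, uniformly in time. Thus $\nu$ is absolutely continuous there.
\end{proof}

\section{Free energy and dissipation}\label{sectionEnergy}

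In this section we fix compact sets $K,Q\subset\Pi$ and a smooth function $\zeta:\Pi\to[0,1]$, which equals $1$ on a neighborhood of $K$ and is supported in the interior of $Q$. We also fix $L\geq1$. The constants depend only on $K,Q,\zeta,L$ and the dimensions $k,l$.

\subsection{Confined states}

\begin{definition}
A smooth, positive, bounded and symmetric function $u$ is \emph{confined} if
\[ \int_\Pi u\dd\mu\leq L\qquad\text{and}\qquad u\leq L\ \text{ on }Q\setminus K. \]
\end{definition}

No quantitative bound is required on $K$, nor outside $Q$. For a confined $u$, with $v=\Gamma*u$ and $J=\nabla u-u\nabla v$, we set
\[ w=\zeta^2u,\qquad v_1=\Gamma*w,\qquad v_2=v-v_1. \]
We have $u-w\leq L$ on $Q$, and $w\leq L$ outside $K$. Hence \eqref{kernelbounds} gives
\begin{equation}\label{cutoffbounds}
|\nabla v_2|\leq C\ \text{ on }\supp\zeta,\qquad 0\leq v_1\leq C\ \text{ on }\supp\nabla\zeta.
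\end{equation}
We define the local entropy, potential energy, free energy and dissipation by
\[ S=\int_\Pi w\log u\dd\mu,\quad E=\int_\Pi wv_1\dd\mu,\quad F=S-\frac E2,\quad D=\int_\Pi\zeta^2\frac{|J|^2}{u}\dd\mu. \]
We shall also use the notation
\[ \Theta=2+\sqrt D,\qquad \omega=\sqrt a\,w,\qquad \psi(x)=\frac1{2\pi}\int\log\frac1{|x-y|}\,\omega(y)\dd y. \]

\subsection{The cost of the drift}

\begin{lemma}\label{drift}
Every confined state satisfies
\[ E\leq C\Theta\qquad\text{and}\qquad \int\big|\nabla(\sqrt a\,\omega)-\omega\nabla\psi\big|\dd x\leq C\Theta. \]
\end{lemma}

\begin{proof}
We start from the identity
\[ \nabla w-w\nabla v_1=\zeta^2J+2\zeta u\nabla\zeta+w\nabla v_2. \]
By the Cauchy--Schwarz inequality and \eqref{cutoffbounds}, the right side has $L^1$ norm at most $C\Theta$. By \eqref{expansion}, the function $v_1-\psi/\sqrt a$ and its gradient are bounded by $C$ on $Q$. Multiplying the identity by $a$, we obtain
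\begin{equation}\label{balance}
\int\Big|\nabla(\sqrt a\,\omega)-\omega\nabla\psi+\frac12\,\omega\psi\,\nabla\log a\Big|\dd x\leq C\Theta.
\end{equation}
The first term inside the absolute value has integral zero, since $\omega$ has compact support. So has the second, since the kernel of $\nabla\psi$ is odd. As $\partial_1\log a=(k-1)/x_1$, it follows that
\[ \frac{k-1}2\int\frac{\omega\psi}{x_1}\dd x\leq C\Theta. \]
Now $k\geq2$, and $\psi\geq-C$ on $Q$. Hence $\int\omega|\psi|\dd x\leq C\Theta$. This bounds the third term in \eqref{balance}, and it bounds $E$ because, by \eqref{expansion},
\begin{equation}\label{Eplanar}
\Big|E-\int\omega\psi\dd x\Big|\leq C.\qedhere
\end{equation}
\end{proof}

\subsection{The mass of small discs}
For $z\in Q$ and $r>0$ we write
\[ m(z,r)=\int_{B(z,r)}\omega\dd x,\qquad \tau(z,r)=\int_{|x-z|>r}\frac r{|x-z|}\,\omega\dd x. \]

\begin{proposition}\label{pohozaev}
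Every confined state satisfies, for $z\in Q$ and $r>0$,
\begin{equation}\label{poh}
m(z,r)\,\big|m(z,r)-8\pi\sqrt{a(z)}\big|\leq C\big(\tau(z,r)+r\Theta\big).
\end{equation}
Furthermore, there exists a constant $\sigma\in(0,\frac12]$ such that
\begin{equation}\label{holefilling}
m(z,r)\leq8\pi\sqrt{a(z)}\,\big(1+C(r\Theta)^\sigma\big)\qquad\text{for } r\leq1/\Theta.
\end{equation}
\end{proposition}

\begin{proof}
Consider the $1$-Lipschitz field $\xi(x)=(x-z)\min\{1,r/|x-z|\}$, which is bounded by $r$, and set
\[ H(x,y)=\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}. \]
We test the second estimate of Lemma~\ref{drift} with $\xi$ and symmetrize:
\begin{equation}\label{tested}
\Big|\int\sqrt a\,\omega\dv\xi\dd x-\frac1{4\pi}\iint H(x,y)\omega(x)\omega(y)\dd x\dd y\Big|\leq Cr\Theta.
\end{equation}
The divergence of $\xi$ is $2$ in $B(z,r)$ and $r/|x-z|$ outside. Hence the first integral equals $2\sqrt{a(z)}\,m+O(\tau+r)$.

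We have $H=1$ on $B(z,r)\times B(z,r)$. For any other pair, labelled so that $|y-z|\geq|x-z|$, we claim that $|H|\leq4r/|y-z|$. If $|y-z|\leq2r$, this follows from $|H|\leq1$. If $|x-z|\leq|y-z|/2$, it follows from $|\xi|\leq r$. In the remaining case both points lie outside the disc, and $|\xi(x)-\xi(y)|\leq2r|x-y|/|y-z|$. The double integral in \eqref{tested} is therefore $m^2+O(\tau)$, which proves \eqref{poh}.

Let us now fix $z$ and set
\[ N(r)=m(z,r)+\tau(z,r)-8\pi\sqrt{a(z)}=\int\min\Big\{1,\frac r{|x-z|}\Big\}\,\omega\dd x-8\pi\sqrt{a(z)}. \]
We have $rN'(r)=\tau(z,r)$. If $m\leq8\pi\sqrt{a(z)}$, then $N\leq\tau$. Otherwise $m$ is bounded from below, and we may divide \eqref{poh} by $m$. In both cases
\[ \sigma N(r)\leq rN'(r)+r\Theta \]
for some constant $\sigma\in(0,\frac12]$; that is, $(r^{-\sigma}N)'\geq-\Theta r^{-\sigma}$. We integrate from $r$ to $1/\Theta$ and use $N\leq C$. This gives $N(r)\leq C(r\Theta)^\sigma$, and \eqref{holefilling} follows.
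\end{proof}

\subsection{Lower bound on the free energy}
We recall the logarithmic Hardy--Littlewood--Sobolev inequality of Carlen~\&~Loss~\cite{CarlenLoss} and Beckner~\cite{Beckner}. If $g\geq0$ is bounded and compactly supported in $\R^2$, with integral $m>0$, then
\begin{equation}\label{logHLS}
\iint\log\frac1{|x-y|}\,g(x)g(y)\dd x\dd y\leq\frac m2\int g\log\frac gm\dd x+\frac{1+\log\pi}2\,m^2.
\end{equation}

\begin{theorem}\label{lowerbound}
There exists a constant $C_1$ such that every confined state satisfies
\[ F\geq-C_1\log(2+D). \]
\end{theorem}

\begin{proof}
Let $r=\Theta^{-1-1/\sigma}$, so that $r\leq1/\Theta\leq\frac12$. By \eqref{holefilling},
\begin{equation}\label{almostcritical}
m(z,r)\leq8\pi\sqrt{a(z)}\,(1+\eta)\quad\text{for all } z\in Q,\qquad \eta=C/\Theta.
\end{equation}
Take a grid of squares of side $r/2$, translated uniformly at random. Two points at distance $d$ fall in different squares with probability $p\leq\min\{1,4d/r\}$, and
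\[ p\log\frac1d\leq\log\frac1r+\frac{4d}r\log_+\frac rd\leq\log\frac1r+2. \]
Taking expectations, we find one grid whose squares $q$ satisfy
\[ \iint\log\frac1{|x-y|}\,\omega(x)\omega(y)\dd x\dd y\leq\sum_qI_q+C\log\frac1r, \]
where $I_q$ denotes the same integral restricted to $q\times q$.

Let $m_q=\int_q\omega\dd x$. We have $q\subset B(z,r)$ for every $z\in q$. Hence \eqref{almostcritical} gives $m_q\leq8\pi(1+\eta)\sqrt a$ at every point of $q\cap Q$. By \eqref{logHLS}, and since $-m_q^2\log m_q\leq m_q$ and $m_q\leq C$,
\[ I_q\leq\frac{m_q}2\int_q\omega\log_+\omega\dd x+Cm_q\leq4\pi(1+\eta)\int_qw\log_+\omega\dd\mu+Cm_q. \]
Now $\log_+\omega\leq\log_+u+C$ and $\int w\log_+u\dd\mu\leq S+C$. Summing over $q$ and using \eqref{Eplanar}, we obtain
\[ \frac E2\leq(1+\eta)(S+C)+C\log\frac1r. \]
We divide by $1+\eta$. Since $E\geq0$, this yields
\[ F=S-\frac E2\geq-\frac{\eta E}2-C\log\frac1r. \]
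By Lemma~\ref{drift} we have $\eta E\leq C$, and $\log\frac1r\leq C\log(2+D)$ by the choice of $r$.
\end{proof}

\subsection{Consequences for the evolution}

\begin{proposition}\label{evolution}
Let $u$ be a solution which is confined for all $t\in(t_0,t_1)$, where $0\leq t_0<t_1\leq T$ and $t_1-t_0\leq1$. Assume that $F(t_0)\leq L$. Then
\begin{gather}
t_1-t_0\leq Ce^{F(t_0)/C_1},\label{lifespan}\\
\int_{t_0}^tD\leq C\log\frac2{t_1-t}\qquad\text{for } t\in(t_0,t_1),\label{logdissipation}\\
\int_{t_0}^{t_1}\sqrt D\leq C(t_1-t_0)^{1/3}.\label{length}
\end{gather}
Moreover, for all $\varphi\in C_c^1(\Pi)$ supported in $\{\zeta=1\}$,
\begin{equation}\label{transport}
\Big|\frac{\mathrm d}{\mathrm dt}\int_\Pi\varphi u\dd\mu\Big|\leq\|\nabla\varphi\|_{L^\infty}\sqrt{LD}.
\end{equation}
\end{proposition}

\begin{proof}
Estimate \eqref{transport} follows from \eqref{divform} and the Cauchy--Schwarz inequality. The function $F$ is continuous on $[t_0,t_1)$. For $t>t_0$, the symmetry of $G$ and \eqref{divform} give
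\begin{align*}
F'&=\int_\Pi\zeta^2(1+\log u-v_1)\,\partial_tu\dd\mu\\
&=-D-\int_\Pi\zeta^2J\cdot\nabla v_2\dd\mu-2\int_\Pi\zeta(1+\log u-v_1)\,J\cdot\nabla\zeta\dd\mu.
\end{align*}
On $\supp\nabla\zeta$ the function $u\,(1+\log u-v_1)^2$ is bounded, by confinement and \eqref{cutoffbounds}. The last two integrals are thus bounded by $C\sqrt D$, and $F'\leq-D/2+C_2$ for some constant $C_2$.

Set $\Phi(t)=-F(t)+(C_2+1)(t-t_0)$. By Theorem~\ref{lowerbound},
\[ \Phi'\geq\frac{2+D}2\geq\frac12e^{-F/C_1}\geq\frac1Ce^{\Phi/C_1}. \]
The positive function $e^{-\Phi/C_1}$ therefore decreases at a rate bounded from below, and
\[ t_1-t\leq Ce^{-\Phi(t)/C_1}\qquad\text{for } t\in[t_0,t_1). \]
For $t=t_0$ this is \eqref{lifespan}. It also gives \eqref{logdissipation}, because $\int_{t_0}^tD\leq2\Phi(t)+2F(t_0)$. Finally, let $h=t_1-t_0$ and cut the interval at the times $t_1-2^{-j}h$. By the Cauchy--Schwarz inequality and \eqref{logdissipation},
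\[ \int_{t_0}^{t_1}\sqrt D\leq C\sum_{j\geq0}\Big(2^{-j}h\log\frac{2^{j+2}}h\Big)^{1/2}\leq Ch^{1/3}.\qedhere \]
\end{proof}

\section{Asymptotic behavior near a singular ring}

In this section $T<+\infty$, and we fix a point $x_0\in\sing$. We choose concentric closed discs $K\subset Q\subset\Pi$ around $x_0$ with $Q\cap\sing=\{x_0\}$, and a cut-off function $\zeta$ as in section~\ref{sectionEnergy}. The closure of $Q\setminus K$ contains no point of $\sing$, so the solution is confined on $(0,T)$ for some $L$. After increasing $L$, Proposition~\ref{evolution} applies with $t_0=\max\{T/2,T-1\}$ and $t_1=T$. We write $m=m_{x_0}$ and $\eps_0=\eps_0(Q,L)$.

\subsection{Selection of the scales}

\begin{lemma}\label{scales}
There exists a sequence $h_j\to0$ along which the quantity
\[ I(h)=\int_{T-h}^T\Big(\frac{T-t}h\Big)^{1/2}D(t)\dd t \]
is bounded.
\end{lemma}

\begin{proof}
Let $h_0=T-t_0$ and $0<\ell<h_0$. By Fubini's theorem and \eqref{logdissipation},
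\begin{align*}
\int_\ell^{h_0}I(h)\frac{\dd h}h
&\leq2\int_{t_0}^T\min\Big\{1,\Big(\frac{T-t}\ell\Big)^{1/2}\Big\}D(t)\dd t\\
&\leq C\sum_{i\geq0}2^{-i/2}\log\frac{2^{i+2}}\ell\leq C\log\frac2\ell.
\end{align*}
Letting $\ell\to0$, we see that $I(h)$ cannot tend to $+\infty$ as $h\to0$.
\end{proof}

For $s\in[-1,0)$ we define the rescaled solutions
\[ u_j(y,s)=h_j\,u\big(x_0+\sqrt{h_j}\,y,\ T+h_js\big). \]

\begin{lemma}\label{limitflow}
Along a subsequence, $u_j(\cdot,s)\dd y$ converges vaguely on $\R^2$ to a measure $\nu_s$, uniformly for $s\in[-1,0)$. With $\nu_0=m\delta_0$, the map $s\mapsto\nu_s$ is vaguely continuous on $[-1,0]$, and $\nu_s(\R^2)=m$ for all $s$.
\end{lemma}

\begin{proof}
Let $a_j(y)=a(x_0+\sqrt{h_j}\,y)/a(x_0)$, which tends to $1$ locally uniformly. Let $\varphi\in C_c^1(\R^2)$ and $-1\leq s<s'<0$. For large $j$, estimate \eqref{transport} and the Cauchy--Schwarz inequality give
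\begin{align*}
\Big|\int\varphi\,a_j\,\big(u_j(s')-u_j(s)\big)\dd y\Big|
&\leq C\|\nabla\varphi\|_{L^\infty}\,h_j^{-1/2}\int_{T+h_js}^{T+h_js'}\sqrt D\\
&\leq C\|\nabla\varphi\|_{L^\infty}\,I(h_j)^{1/2}\Big(\int_s^{s'}|\varsigma|^{-1/2}\dd\varsigma\Big)^{1/2}\\
&\leq C\|\nabla\varphi\|_{L^\infty}\,|s'-s|^{1/4}.
\end{align*}
By Proposition~\ref{final}, the limit of $\int\varphi\,a_ju_j(s')\dd y$ as $s'\to0$ is
\[ \int\varphi\Big(\frac{x-x_0}{\sqrt{h_j}}\Big)\frac{a(x)}{a(x_0)}\dd\nu(x), \]
which tends to $m\varphi(0)$ as $j\to\infty$. The masses of $u_j$ on compact sets are eventually bounded by a fixed constant. The Arzel\`a--Ascoli theorem and a diagonal argument thus provide the limit $\nu_s$, and
\[ \Big|\int\varphi\dd\nu_s-\int\varphi\dd\nu_{s'}\Big|\leq C\|\nabla\varphi\|_{L^\infty}|s-s'|^{1/4}\qquad\text{for } s,s'\in[-1,0]. \]
We take $s'=0$ and apply this to $\varphi(\cdot/R)$, where $0\leq\varphi\leq1$ and $\varphi=1$ near $0$. Letting $R\to+\infty$ gives $\nu_s(\R^2)=m$.
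\end{proof}

\subsection{Vanishing of the diffuse part}

\begin{proposition}\label{atomic}
For every $s\in(-1,0]$, the measure $\nu_s$ is a finite sum of Dirac masses.
\end{proposition}

\begin{proof}
Call a point $(y,s)\in\R^2\times(-1,0]$ \emph{regular} if $\nu_s(\{y\})<\eps_0$. At each time there are at most $m/\eps_0$ points that are not regular.

Let $(y,s)$ be regular. By Lemma~\ref{limitflow}, there is a disc around $y$ on which $u_j$ has mass less than $\eps_0$, for all large $j$ and all times in $[-1,0)$ close to $s$. Lemma~\ref{epsreg}, with $\kappa=0$, is invariant under our rescaling. It shows that the functions $u_j$ are uniformly bounded near $(y,s)$. By \eqref{nondivform} and \eqref{driftbound}, on a smaller neighborhood they solve equations
\[ \partial_su_j=\Delta u_j+b_j\cdot\nabla u_j+c_ju_j \]
with uniformly bounded coefficients. By (P2) they are equicontinuous, up to the final time when $s=0$. Hence the set of regular points is relatively open, and on this set $\nu_s$ has a jointly continuous density $g$, which is the locally uniform limit of $u_j$. Passing to the limit in (P3) and using the continuity of $g$, we obtain:
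\begin{equation}\label{strongmax}
\text{if } g(y,s)=0,\ \text{ then } g=0\ \text{ on } B(y,r)\times(s-r^2,s]\ \text{ for some } r>0.
\end{equation}
The complement of a finite set in the plane is connected. Therefore, if $g(\cdot,s)$ vanishes at one regular point, it vanishes at all regular points of the same time.

Let $Z$ be the set of times at which this happens. We have $0\in Z$, because $\nu_0=m\delta_0$. The set $Z$ is closed in $(-1,0]$, because $g$ is continuous on a relatively open set that meets every time slice. By \eqref{strongmax}, it contains an interval to the left of each of its points. Hence $Z=(-1,0]$, and $\nu_s$ is carried by the points that are not regular.
\end{proof}

\subsection{Proof of the quantization}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The limit of $u(t)\dd X$ is invariant under $SO(k)\times SO(l)$. An atom $m_x\delta_x$ of $\nu$ thus corresponds to the measure $m_x\Haus|_{\Sigma_x}$. In view of Proposition~\ref{final}, it remains to prove that $m$ is a multiple of $8\pi$, and that the singularity at $x_0$ is of type~II.

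The integral of $D$ over $[T-3h_j/4,\,T-h_j/4]$ is at most $2I(h_j)$. There exist therefore times $t_j=T+h_js_j$, with $s_j\in[-\frac34,-\frac14]$, such that
\begin{equation}\label{goodtime}
\sqrt{h_j}\,\Theta(t_j)\leq C.
\end{equation}
We may assume that $s_j\to s$, so that $u_j(\cdot,s_j)\dd y\to\nu_s$. Let $y$ be an atom of $\nu_s$, of weight $m'>0$. By Proposition~\ref{atomic}, there exists $d>0$ such that $\nu_s=m'\delta_y$ on $B(y,2d)$.

Fix $\theta\in(0,d)$. We apply \eqref{poh} to the state $u(t_j)$, with
\[ z_j=x_0+\sqrt{h_j}\,y,\qquad r_j=\theta\sqrt{h_j}. \]
We have $m(z_j,r_j)\to\sqrt{a(x_0)}\,m'$. The annulus $r_j\leq|x-z_j|\leq d\sqrt{h_j}$ carries a mass that tends to $0$, so that $\limsup_j\tau(z_j,r_j)\leq C\theta/d$. By \eqref{goodtime}, $r_j\Theta(t_j)\leq C\theta$. In the limit we obtain
\[ a(x_0)\,m'\,|m'-8\pi|\leq C\theta\,(1+1/d). \]
Since $\theta$ is arbitrary, $m'=8\pi$. Hence $m=\nu_s(\R^2)$ is $8\pi$ times the number of atoms of $\nu_s$.

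Finally, if $(T-t)u$ were bounded near $x_0$, the functions $u_j(\cdot,s_j)$ would be locally uniformly bounded and $\nu_s$ would have no atom. This contradicts $m>0$.
\end{proof}

\section{Construction of collapsing rings}

In this section we apply Proposition~\ref{evolution} from the initial time on. A state of low free energy has a short life, by \eqref{lifespan}. During this time its mass hardly moves, by \eqref{length}, so that it cannot escape the region where these estimates hold.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Fix a compact neighborhood $Q\subset U$ of $K_0$, and let $\eps_0=\eps_0(Q,L)$. For $\delta>0$, denote by $K_i$ the set of points at distance at most $i\delta$ from $K_0$. We fix $\delta$ so small that $K_6\subset Q$ and $4\pi\delta^2L\leq\eps_0/2$. We take $K=K_2$, and a cut-off function $\zeta$ equal to $1$ on $K_4$ and supported in $K_5$. We also set
\[ L_1=H_0\max\{\delta^{-2},L\}. \]

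For $x\in\partial K$, the disc $B(x,2\delta)$ lies in $K_4\setminus K_0$, and therefore
\begin{equation}\label{initialmass}
\int_{B(x,2\delta)}u_0\dd y\leq\frac{\eps_0}2.
\end{equation}
Let $t_1$ be the largest time, not greater than $\min\{T,1/(2L_1)\}$, such that
\begin{equation}\label{bootstrap}
\int_{B(x,\delta)}u(t)\dd y\leq\eps_0\qquad\text{for all } x\in\partial K\text{ and } t\in[0,t_1).
\end{equation}
It is positive, since $u$ is continuous with values in $L^1$.

Lemma~\ref{epsreg}, with $\kappa=1/L$, gives $u\leq L_1$ on $\partial K\times(0,t_1)$. On the open set $\R^n\setminus P^{-1}(K)$, which contains the axis, we have $\partial_tu=\Delta u-\nabla v\cdot\nabla u+u^2$ and $u_0\leq L_1$. Both $u$ and $\nabla v$ are bounded on compact subintervals of $[0,T)$. We may thus compare $u$ with the solution $L_1/(1-L_1t)$ of the same equation, and we get
\begin{equation}\label{exterior}
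u\leq2L_1\qquad\text{on }\big(\R^n\setminus P^{-1}(K)\big)\times(0,t_1).
\end{equation}
In particular the solution is confined on $(0,t_1)$, with the constant $2L_1$.

Let us compare $F(0)$ with $\free(u_0)$. The function $(1-\zeta^2)u_0$ is bounded by $L$ in $L^1\cap L^\infty$, so its potential is bounded by $C$. The two potential energies therefore differ by at most $C$. The elementary inequality $u\log u\geq-|X|^2u-e^{-|X|^2}$ gives $\int(1-\zeta^2)u_0\log u_0\dd X\geq-C$. Hence $F(0)\leq\free(u_0)+C$.

If $F_0$ is large, then $F(0)\leq0$, and \eqref{lifespan} yields
\begin{equation}\label{short}
t_1\leq Ce^{\free(u_0)/C_1}<\frac1{2L_1}.
\end{equation}
Let $\varphi\in C_c^1(\Pi)$ be supported in $K_4$. We apply \eqref{transport} to $\varphi/a$ and use \eqref{length}:
\begin{equation}\label{littlemotion}
\Big|\int\varphi\,\big(u(t)-u_0\big)\dd x\Big|\leq C\|\varphi\|_{C^1}\,t_1^{1/3}\qquad\text{for } t<t_1.
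\end{equation}
For $x\in\partial K$, take for $\varphi$ a translate of a fixed cut-off function, equal to $1$ on $B(x,\delta)$ and supported in $B(x,2\delta)$. By \eqref{initialmass}, \eqref{short} and \eqref{littlemotion}, the bound \eqref{bootstrap} improves to $3\eps_0/4$ when $F_0$ is large. By continuity in $L^1$ and maximality of $t_1$, this forces $t_1=T$.

Thus $T$ satisfies \eqref{short}, and $\|u(t)\|_{L^\infty}\to+\infty$. By \eqref{exterior}, the blow-up set is a non empty subset of the compact set $P^{-1}(K)$. By Theorem~\ref{thmA}, the set $\sing\subset K$ is finite. Finally, take in \eqref{littlemotion} a function with $0\leq\varphi\leq1$ and $\varphi=1$ on $K$, and let $t\to T$:
\[ 8\pi\sum_{x\in\sing}N_x\leq\int\varphi\dd\nu\leq\int_Uu_0\dd x+CT^{1/3}. \]
The claimed bounds follow with $c=1/(4C_1)$, after increasing $F_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
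Let $B=B(x_0,\eps)$. We have $u_0\leq2L\eps^{-2}$ on $B$ and $u_0\leq L$ elsewhere, and $\int_Bu_0\dd\mu=a(x_0)m+O(\eps)$. Hence
\[ \int_{\R^n}u_0\log u_0\dd X\leq2a(x_0)\,m\log\frac1\eps+C. \]
We keep only the pairs of $B\times B$ in the potential energy, and use \eqref{expansion}:
\[ \int_{\R^n}u_0\,(\Gamma*u_0)\dd X\geq\frac{a(x_0)\,m^2}{2\pi}\log\frac1\eps-C. \]
Consequently,
\[ \free(u_0)\leq-\frac{a(x_0)}{4\pi}\,m\,(m-8\pi)\log\frac1\eps+C. \]
Let $N$ be the integer part of $m/(8\pi)$. Choose $r>0$ such that $B(x_0,2r)\subset U\cap\Pi$ and $m+4\pi r^2L<8\pi(N+1)$. For small $\eps$, Theorem~\ref{thmB} applies with the compact set $\overline{B(x_0,r)}$, the open set $B(x_0,2r)$, and constants independent of $\eps$. It gives $T\leq\eps^c$ for some $c>0$, and
\[ 8\pi\leq8\pi\sum_{x\in\sing}N_x\leq m+4\pi r^2L+\eps^c<8\pi(N+1).\qedhere \]
\end{proof}

\begin{example}
Let $u_0$ be any admissible datum, and let $x_0\in\Pi$. We add to $u_0$ the function $u^\sharp$ equal to $12\eps^{-2}$ on $B(x_0,\eps)$ and to $0$ elsewhere, for which $m=12\pi$. By Corollary~\ref{corC}, if $\eps$ is small, every admissible datum within distance $1$ of $u_0+u^\sharp$ for the norm $\|\cdot\|$ blows up on exactly one ring. The added mass is $12\pi a(x_0)+O(\eps)$, which is arbitrarily small when $x_0$ is close to the axis. This proves the density statement of the introduction.
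\end{example}

\begin{example}
In $\R^3$, a singular circle of radius $r$ carries the mass $16\pi^2Nr$ with $N\geq1$. An admissible axisymmetric solution of mass $M$ thus has no blow-up point at a distance greater than $M/(16\pi^2)$ from the axis. Corollary~\ref{corC}, with $u^\flat=0$ and $m$ close to $8\pi$, shows that this constant is optimal. In $\R^4=\R^2\times\R^2$, the same corollary provides solutions whose blow-up set is exactly one flat torus.
\end{example}

\appendix

\section{Expansion of the Green function}\label{appendix}

In this section we prove Proposition~\ref{green}. The operator $-\dv(a\nabla\cdot)$ is the one that defines the stream function in a lake of depth $1/a$. As in~\cite{Dekeyser,DVS}, we subtract a weighted logarithm from its Green function and apply elliptic regularity to the difference.

\begin{proof}[Proof of Proposition~\ref{green}]
Let $Q'\subset\Pi$ be a compact neighborhood of $Q$, and let $y\in Q$. The function $G(\cdot,y)$ is the Newtonian potential of the uniform probability measure on $\Sigma_y$. It is therefore bounded in $L^1(Q')$, uniformly in $y$, and it solves
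\[ -\dv\big(a\nabla G(\cdot,y)\big)=\delta_y \]
in the sense of distributions on $\Pi$. Let $V=\Delta\sqrt a/\sqrt a$, which is smooth on $\Pi$. The identity $\dv(a\nabla(g/\sqrt a))=\sqrt a\,(\Delta g-Vg)$ shows that $g=\sqrt{a\,a(y)}\;G(\cdot,y)$ solves $-\Delta g+Vg=\delta_y$. Hence the difference
\[ \rho(x)=g(x)-\frac1{2\pi}\log\frac1{|x-y|} \]
satisfies
\[ -\Delta\rho+V\rho=-\frac V{2\pi}\log\frac1{|x-y|}. \]
The right side is bounded in $L^3(Q')$, and $\rho$ is bounded in $L^1(Q')$, uniformly in $y$. By interior elliptic estimates~\cite{GilbargTrudinger}, $\rho$ is bounded in $W^{2,3}$, and thus in $C^1$, on a neighborhood of $Q$. This proves \eqref{expansion}, with $R(x,y)=\rho(x)/\sqrt{a(x)a(y)}$.

The expansion \eqref{expansion}, applied on $Q'$, gives \eqref{kernelbounds} for $y\in Q'$. If $y\notin Q'$, then $|x-y|$ is bounded from below. Since $|X-Y|\geq|x-y|$ for $X\in\Sigma_x$ and $Y\in\Sigma_y$, we have $G(x,y)\leq C|x-y|^{2-n}$ and $|\nabla_xG(x,y)|\leq C|x-y|^{1-n}$, and \eqref{kernelbounds} follows.
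\end{proof}

\end{document}
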